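\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}

\title{Law of Large Numbers and Large Deviations for a Driven Tracer in Symmetric Exclusion in Dimension at Least Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a tracer in the symmetric exclusion process on $\Z^d$, $d\ge3$, whose jump rates are arbitrary local functions of the configuration. This covers the tagged particle driven by a constant force and the random walk on top of the exclusion process. We prove a pathwise large-deviation principle by means of a Hamilton-Jacobi equation, and we show that its Hamiltonian is differentiable at the origin. Hence the tracer has a deterministic velocity, with exponential concentration, at every density and for all rates. For the driven tagged particle, every non-zero force produces a non-zero velocity.
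\end{abstract}

\noindent\textbf{Keywords.} Exclusion process, driven tagged particle, dynamic random environment, law of large numbers, large deviations, Hamilton-Jacobi equations.

\section{Introduction}

In this paper we ask whether a particle that is pulled through a lattice gas acquires a well-defined velocity. The gas is the symmetric exclusion process. If the tagged particle jumps like all the others, then the Bernoulli measure is invariant for the gas seen from that particle. This is the basis of the law of large numbers~\cite{Saa} and of the central limit theorem~\cite{KV}. A force on the tagged particle destroys the invariance. Since the gas conserves mass, it also forgets slowly, and the usual mixing arguments do not apply.

\medskip
The driven particle is a basic model for the Einstein relation~\cite{FGL}. Landim, Olla and Volchan~\cite{LOV} showed that for nearest-neighbour jumps in one dimension its displacement is of order $\sqrt t$. In the other cases linear growth is conjectured; see~\cite{LOV,Wan}. For $d\ge3$, Loulakis~\cite{Lou} proved the Einstein relation, which determines the mean displacement to first order in a small force. To our knowledge, the existence of a velocity at a fixed force has remained open.

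\medskip
The same question is a standing problem for a random walk that reads the exclusion process without disturbing it. In one dimension, laws of large numbers are known under a strong drift~\cite{ASV}, for fast or slow environments~\cite{HS}, and, by monotonicity, outside exceptional densities~\cite{HKT,CKR}. Monotonicity is lost in higher dimensions, and the related result~\cite{BHSST} for independent particles needs a drift and a high density. As for large deviations, a quenched principle holds in ergodic environments under ellipticity~\cite{CDRRS}, and an annealed one holds for attractive spin-flip environments in one dimension~\cite{AHR}. The undriven tagged particle in one dimension is treated in~\cite{SV}.

\medskip
We prove the law of large numbers for both models in every dimension $d\ge3$, with no assumption of smallness, drift, monotonicity or ellipticity. We also prove the annealed pathwise large-deviation principle, and linear growth for every non-zero force. Dimensions one and two are not covered.

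\medskip
Our route is the one that Peletier and Schlottke~\cite{PS}, building on Feng and Kurtz~\cite{FK}, take for molecular motors. There a position is driven by a fast variable. The growth rate $\cH(p)$ of its exponential moments is a principal eigenvalue, and so does not depend on the initial value of that variable. The comparison principle for a Hamilton-Jacobi equation turns this into a pathwise large-deviation principle, and the velocity is $\nabla\cH(0)$.

Our fast variable is the part of the gas that the tracer has inspected. We have no eigenfunction, and we prove directly that the growth rate does not depend on this variable. The main work is the differentiability of $\cH$ at the origin. The idea of studying the zeros of a rate function through stationary processes is due to Varadhan~\cite{Var}; see also~\cite{Ras}. Following labelled particles in the stirring construction is standard, as in~\cite{ASV}. The new ingredient is Proposition~\ref{prop:escape}, which shows that a tracer can escape through the particles it has met before, because it cannot tell them from fresh ones.

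\subsubsection*{Overview of the paper}

Section~\ref{sec:example} describes the results for the driven tagged particle. Section~\ref{sec:prelim} introduces the general model and Section~\ref{sec:main} states the theorems. Section~\ref{sec:dilution} contains two estimates on the spreading of inspected particles. The theorems are proved in Sections~\ref{sec:ldp}, \ref{sec:lln} and~\ref{sec:sym}.

\section{Example---a tagged particle driven by a force}\label{sec:example}

\subsection{Definition of the system}

Put a tagged particle at the origin of $\Z^3$, and occupy each other site independently with probability $\rho\in(0,1)$. An ordinary particle attempts to jump to each neighbouring site at rate one. The tagged particle, at position $X_t$, attempts the nearest-neighbour jump $z$ at rate $e^{F\cdot z/2}$, where $F\in\R^3$ is the force. Jumps to occupied sites are suppressed.

\subsection{Large deviations and velocity for this example}

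Our results show that $\cH(p)=\lim_{t\to\infty} t^{-1}\log\EE e^{p\cdot X_t}$ exists. The rescaled path $X_{n\cdot}/n$ satisfies a large-deviation principle with rate function $\int\cL(\dot x)\,\dd t$, where $\cL$ is the Legendre transform of $\cH$. The function $\cL$ has exactly one zero $v$, and $F\cdot v>0$ if $F\neq0$.

The following heuristic shows the difficulty. Suppose that both a ballistic and a diffusive behaviour were possible. After a long diffusive period, the particles met so far have density about $1/b$ at distance $b$ from the tracer. A ballistic escape therefore meets $\sum_b1/b=\infty$ of them, and the process cannot regenerate. But the tracer does not know which particles it has met before. At distance $b$ it only perceives a bias of order $1/b$, and $\sum_b1/b^2<\infty$. As in Kakutani's theorem on product measures, such a bias should not prevent the escape. Section~\ref{sec:lln} turns this into a proof.

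\section{Preliminaries}\label{sec:prelim}

Fix $d\ge3$ and $\rho\in(0,1)$, and put $\vartheta=\min(\rho,1-\rho)$. Let $a:\Z^d\to[0,\infty)$ be symmetric, with a finite support that generates $\Z^d$. A \emph{bond} is a pair $\{x,y\}$ with $a(y-x)>0$. We write $B_r(x)$ for the lattice ball, and $B_r=B_r(0)$. Constants $c,C>0$ may change from line to line.

\begin{definition}[Tracer]\label{def:tracer}
Let $c_z\ge0$, for $z$ in a finite subset of $\Z^d\setminus\{0\}$, be functions of finitely many coordinates of $\eta\in\{0,1\}^{\Z^d}$. The values of $\eta$ at the ends of a bond $\{x,y\}$ are exchanged at rate $a(y-x)$. The tracer starts at $X_0=0$ and jumps from $x$ to $x+z$ at rate $c_z(\eta(x+\cdot))$. We consider two versions.
\begin{enumerate}[(a)]
\item \emph{Random walk.} The tracer has no effect on $\eta$. We put $\LL=\Z^d$.
\item \emph{Tagged particle.} The site of the tracer carries no value, and bonds that contain it are inactive. When the tracer jumps from $x$ to $x+z$, the value at $x+z$ moves to $x$. We put $\LL=\Z^d\setminus\{0\}$.
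\end{enumerate}
Under $\PP$, the initial values on $\LL$ are independent Bernoulli($\rho$) variables.
\end{definition}

The \emph{driven tagged particle} is version (b) with $c_z(\eta)=q(z)(1-\eta(z))$.

\medskip
\noindent\emph{Labels.} Each bond has a Poisson clock of rate $a(y-x)$. Each $z$ has a Poisson clock of rate $\max c_z$, whose rings are accepted with probability $c_z/\max c_z$ by means of independent uniform variables. We call the latter clocks the tracer clocks. Each site of $\LL$ initially holds a \emph{label}. Labels move with the exchanges, and each carries its initial value as a permanent \emph{mark}. The \emph{free flow} $\Phi_{s,t}$ is the permutation of $\Z^d$ obtained by performing the exchanges of all bond clocks in $(s,t]$, ignoring the tracer.

Fix $R$ larger than the ranges of $a$, of the jumps and of the functions $c_z$. The \emph{window} is $B_R(X_t)$, and a label is \emph{seen} when it is in the window. Outside the window, labels follow the free flow.

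\begin{definition}[States]
A \emph{state} is an element $\xi\in\{0,1,*\}^{\LL}$, and $S(\xi)=\{x:\xi(x)\ne*\}$ is its set of \emph{known} sites. Under $\PP_\xi$, the labels of $S(\xi)$ have the marks given by $\xi$, and the other marks are independent Bernoulli($\rho$). The state $\xi_t$ records, relative to $X_t$, the positions and marks of the labels that were known initially or have been seen by time $t$.
\end{definition}

Thus $\PP$ corresponds to $\xi\equiv*$. Given the clocks and the marks seen so far, the unknown marks are independent Bernoulli($\rho$). We may therefore use the \emph{sequential construction}, in which the $i$-th unknown label to be seen receives the $i$-th term of an i.i.d.\ sequence, with ties broken by position. The process $(\xi_t)$ is a Feller process on the compact set of states with no $*$ in $B_R$. Its generator maps local functions to local functions, and these form a core.

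\medskip
\noindent\emph{Standard facts.} Let $p_t$ be the transition kernel of the random walk $Y$ with jump rates $a$. Let $O_t=\bigcup_{s\le t}\Phi_{s,t}(B_R(X_s))$. This set contains the positions of all labels seen by time $t$.
\begin{enumerate}[(F1)]
\item We have $p_t(x)\le C(1+t)^{-d/2}e^{-c|x|/\sqrt{1+t}}$. The walk travels a distance $r$ before time $t$ with probability at most $Ce^{-c\min(r,r^2/t)}$.
\item For $S\subset\Z^d$ and finite $B$, we have $\PP(B\subset\Phi_{0,t}(S))\le\prod_{y\in B}(p_t*\one_S)(y)$. This is Liggett's inequality~\cite[Proposition VIII.1.7]{Lig}.
\item The rings of the tracer clocks and of the bonds meeting the window form a Poisson process $N_t$ of constant rate. The length of the tracer's path and $|O_t|$ are at most $C(1+N_t)$. With (F1) it follows that $O_t\subset B_r$ for all $t\le cr$, except with probability $Ce^{-cr}$.
\item Consider the $\sigma$-field generated by the clocks, the uniform variables and the marks seen by time $T\le\infty$. On the event that at most $k$ labels of $S(\xi)$ are seen, $\PP_\xi\le\vartheta^{-k}\PP$ on this $\sigma$-field.
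\end{enumerate}

\section{Main results}\label{sec:main}

The first two theorems hold for every tracer of Definition~\ref{def:tracer}.

\subsection{Large-deviation principle}

\begin{theorem}[Large deviations]\label{thm:ldp}
The limit $\cH(p)=\lim_{t\to\infty}t^{-1}\log\EE e^{p\cdot X_t}$ exists for all $p\in\R^d$. Let $\cL(v)=\sup_p[p\cdot v-\cH(p)]$. Under $\PP$, the processes $(X_{nt}/n)_{t\ge0}$ satisfy a large-deviation principle in $D_{\R^d}[0,\infty)$ with speed $n$ and good rate function
\[
\mathcal I(x)=\int_0^\infty\cL(\dot x(t))\,\dd t
\]
for absolutely continuous $x$ with $x(0)=0$, and $\mathcal I(x)=\infty$ otherwise.
\end{theorem}

\subsection{Law of large numbers}

\begin{theorem}[Existence of the velocity]\label{thm:lln}
The Hamiltonian $\cH$ is differentiable at $0$. With $v=\nabla\cH(0)$, we have $X_t/t\to v$ almost surely and in $L^1(\PP)$. For every $\varepsilon>0$ there are $c,C>0$ such that
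\[
\PP(|X_t-vt|>\varepsilon t)\le Ce^{-ct},\qquad t\ge0.
\]
\end{theorem}

The exponential bound depends on the dimension: for $d=1$, a slow-down of the random walk can have sub-exponential cost~\cite{AHR}.

\subsection{A force produces transport}

\begin{theorem}[Symmetry and transport]\label{thm:force}
Consider the driven tagged particle with $q(z)=q_0(z)e^{F\cdot z/2}$, where $q_0$ is symmetric and its support spans $\R^d$. Then $\cH(p)=\cH(-F-p)$ for all $p$. If $F=0$ then $v=0$, and if $F\ne0$ then $F\cdot v>0$.
\end{theorem}

Every choice of positive nearest-neighbour rates $q$ has this form.

\section{Dilution of the known labels}\label{sec:dilution}

For a finitely supported function $w\ge0$ on $\Z^d$ and for $L\ge0$, put
\[
U(w)=\sum_{j=0}^\infty\|p_j*w\|_\infty,\qquad D_{w,L}(\xi)=\max_{z\in B_L}\sum_{x\in S(\xi)}w(x-z).
\]
The sum $U(w)$ is finite because $d\ge3$. The first lemma bounds the number of known labels around the tracer, on average in time.

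\begin{lemma}\label{lem:occupation}
There is a constant $C$ such that for all $w\not\equiv0$, $L\ge0$, $\sigma\in[0,1]$ and integers $T\ge1$,
\[
\EE\exp\Big(\frac1{8U(w)}\sum_{k=0}^{T-1}D_{w,L}(\xi_{\sigma+k})\Big)\le(2+L)^{CT}.
\]
\end{lemma}

\begin{proof}
Normalize so that $U(w)=1/4$. Fix sites $z_0,\dots,z_{T-1}$ and define
\[
\psi(t,x)=E\Big[\exp\sum_{k<T:\ \sigma+k>t}w(Y_{\sigma+k}-z_k)\ \Big|\ Y_t=x\Big].
\]
We use $e^w\le1+2w$, expand the product and apply the Markov property, as in Khasminskii's lemma. This gives $1\le\psi\le\sum_{j\ge0}(2U(w))^j=2$.

Let $G(t,O)=\prod_{x\in O}\psi(t,x)$. The generator of the free flow, applied to $G$, equals
\[
G\sum_{x\in O,\,y\notin O}a(y-x)\Big(\frac{\psi(t,y)}{\psi(t,x)}-1\Big).
\]
Adding the terms with $y\in O$ can only increase this, since $r+1/r\ge2$ for $r>0$. Between the times $\sigma+k$, the enlarged expression equals $-\partial_tG$.

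The set $O_t$ follows the free flow, except that at most $|B_R|$ sites are added at each jump of $N$. Each added site multiplies $G$ by at most two. Hence
\[
e^{-Ct}\,G(t,O_t)\exp\sum_{k<T:\ \sigma+k\le t}\ \sum_{x\in O_{\sigma+k}}w(x-z_k)
\]
is a supermartingale for a suitable $C$. So $\EE\exp\sum_k\sum_{x\in O_{\sigma+k}}w(x-z_k)\le e^{CT}$.

Let $A=\sum_kD_{w,L}(\xi_{\sigma+k})$, and let $\ell$ be the length of the polygon through $0,X_\sigma,\dots,X_{\sigma+T-1}$. We sum the last bound over all polygons, with weight $e^{-\ell}$, and over all $T$-tuples of translations in $B_L$. This yields $\EE e^{A-\ell}\le(2+L)^{CT}$. By (F3), $\EE e^{\ell}\le e^{CT}$. The Cauchy-Schwarz inequality now bounds $\EE e^{A/2}$ as claimed.
\end{proof}

The second lemma shows that the tracer meets few labels from a dilute set.

\begin{lemma}\label{lem:returns}
For all $\varepsilon,K>0$ there are $\delta,\kappa>0$ such that the following holds for large $T$. If $p_{\delta T}*\one_{S(\xi)}\le\kappa$ on $B_{T^2}$, then
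\[
\PP_\xi\big(\text{more than $\varepsilon T$ labels of $S(\xi)$ are seen by time $T$}\big)\le e^{-KT}.
\]
\end{lemma}

\begin{proof}
We may discard finitely many events of probability $e^{-2KT}$. By (F3), for small $\delta$ we may assume that at most $\varepsilon T/2$ labels are seen by time $\delta T$.

Let $A=\Phi_{0,\delta T}(S(\xi))$. Let $Z$ be the set of sites whose free trajectory, started at time $\delta T$, meets the window during $[\delta T,T]$. A label of $S(\xi)$ that is first seen in $(\delta T,T]$ lies in $A\cap Z$ at time $\delta T$. For a large constant $K'$, we may assume that $N_T$, $|Z|$ and $|X_{\delta T}|$ are at most $K'T$, and that $Z\subset B_{T^2}$.

Condition on the clocks after time $\delta T$, which are independent of $A$. Then $Z$ is determined by $X_{\delta T}$ and by the list of accepted tracer rings. So there are at most $CT^d2^{K'T}$ candidates for $Z$. For each candidate, (F2) shows that $|A\cap Z|\ge\varepsilon T/2$ has probability at most $2^{K'T}\kappa^{\varepsilon T/2}$. A union bound with small $\kappa$ finishes the proof.
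\end{proof}

\section{Proof of the large-deviation principle}\label{sec:ldp}

\subsection{Strategy of proof}

In~\cite{PS}, a positive eigenfunction on a compact space removes the dependence on the fast variable. The next proposition takes over this role, for the states that can be reached at exponential cost.

\begin{proposition}\label{prop:forget}
Fix $K$. As $T\to\infty$,
\[
-CT^{0.95}\le\log\EE_\xi e^{\varphi(X_t)}-\log\EE e^{\varphi(X_t)}\le o(T),
\]
uniformly over $t\le T$, states with $|S(\xi)|\le KT$, and $K$-Lipschitz functions $\varphi:\R^d\to\R$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:ldp}}

We use two consequences of (F3), for $K$-Lipschitz $\varphi$ with $\varphi(0)=0$ and $t\le T$. First, $\EE_\xi e^{\varphi(X_t)}\ge e^{-CT}$ and $\EE_\xi e^{2\varphi(X_t)}\le e^{CT}$. So for large $K'$, removing an event of probability $e^{-K'T}$ changes $\EE_\xi e^{\varphi(X_t)}$ by a factor of at most two. In particular we may restrict to $N_t\le CT$. Second, $t\mapsto\log\EE_\xi e^{\varphi(X_t)}$ is Lipschitz, uniformly in $\xi$ and $\varphi$.

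\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Let $\Lambda_t=\log\EE e^{p\cdot X_t}$. The Markov property and Proposition~\ref{prop:forget} give
\[
\Lambda_{s+t}\ge\Lambda_s+\Lambda_t-C(s+t)^{0.95}.
\]
A sequence that is superadditive up to an increasing error $e(n)$ with $\sum_ne(n)/n^2<\infty$ has a limiting slope~\cite{BE}. Hence $\cH(p)$ exists. It is finite and convex, and $\cH(0)=0$.

For Lipschitz $f$, define
\[
V_n(t)f(x)=\frac1n\log\EE e^{nf(x+X_{nt}/n)}.
\]
These functions are Lipschitz in $(t,x)$, uniformly in $n$. Let $u$ be a locally uniform limit along a subsequence. By the Markov property and Proposition~\ref{prop:forget}, along this subsequence
\[
u(t,x)=\lim_nV_n(s)[u(t-s,\cdot)](x),\qquad0<s<t.
\]
On the right we may restrict to $|X_{ns}/n|\le Cs$. Let a smooth function $\phi$ touch $u$ from above at $(t,x)$, and let $p=\nabla\phi(t,x)$. Taylor expansion gives
\[
\phi(t,x)\le\phi(t,x)-s\,\partial_t\phi(t,x)+s\,\cH(p)+O(s^2).
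\]
The reverse inequality holds if $\phi$ touches from below. So $u$ is a Lipschitz viscosity solution of
\[
\partial_tu=\cH(\nabla u),\qquad u(0,\cdot)=f.
\]
By the comparison principle this solution is unique, and it is given by the Hopf-Lax formula. Thus the whole sequence converges:
\[
V_n(t)f(x)\to\sup_y\,[f(x+y)-t\cL(y/t)].
\]

Let $0=t_0<\dots<t_k$ and $s_j=t_j-t_{j-1}$, and put $\Delta_j=(X_{nt_j}-X_{nt_{j-1}})/n$. Applying Proposition~\ref{prop:forget} repeatedly, we find for Lipschitz $f_j$ that
\[
\frac1n\log\EE e^{n\sum_jf_j(\Delta_j)}\to\sum_j\sup_y\,[f_j(y)-s_j\cL(y/s_j)].
\]
Take $f_j(y)=-M|y-y_j|$ and let $M\to\infty$. This gives matching upper and lower bounds for small balls around $(y_1,\dots,y_k)$, with rate $\sum_js_j\cL(y_j/s_j)$.

By (F3), the processes are exponentially tight and exponentially close to continuous paths. So the finite-dimensional principles lift to path space, and the rate function is the supremum of the above sums over all partitions~\cite[Chapter~4]{FK}. Since $\cL$ is convex, lower semicontinuous and superlinear, this supremum equals $\mathcal I$, as in~\cite[Lemma~5.1.6]{DZ}.
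\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forget}]
Write $S=S(\xi)$. For fixed $\delta$ we have $p_{\delta T}*\one_S\le CKT(\delta T)^{-d/2}\to0$. So Lemma~\ref{lem:returns} and (F4) give $\EE_\xi e^{\varphi(X_t)}\le2\vartheta^{-\varepsilon T}\EE e^{\varphi(X_t)}$ for every $\varepsilon>0$ and large $T$. This is the upper bound.

For the lower bound, let $g=T^{0.95}$ and $g'=g+1/T$. Condition on the event that no tracer clock rings before $g'$, which has probability at least $e^{-Cg}$. Until $g'$, the set $S_s$ of positions of the labels of $S$ is then an exclusion process on $\LL$. We claim that for every $Z\subset\LL$ with $|Z|\le CT$,
\begin{equation}\label{eq:avoid}
P(S_{g'}\cap Z=\emptyset)\ge e^{-Cg}.
\end{equation}

The graph $\LL$ satisfies the $d$-dimensional isoperimetric inequality, so its heat kernel at time $g$ is at most $Cg^{-d/2}$. Hence, with probability at least $1/2$,
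\[
|S_g\cap Z|\le CT^2g^{-3/2}=CT^{0.575}.
\]
Within graph distance $CT^{1/3}$ of any site there is a site outside both $Z$ and the current set. By shifting particles along a path, we can transfer one particle there in $CT^{1/3}$ steps, with no other net change. So a set disjoint from $Z$ can be reached in $k\le CT^{0.91}$ steps. The total jump rate of $S_s$ is at most $CT$. Exactly these steps therefore occur during $[g,g']$ with probability at least $c\,(c/T)^k/k!\ge e^{-Cg}$. This proves~\eqref{eq:avoid}.

At time $g'$, start a second tracer with the same clocks, after resampling the marks on $S_{g'}$. It has law $\PP$ and is independent of $S_{g'}$. Let $Z$ be the set of positions, at time $g'$, of the labels it sees within time $t$. If $S_{g'}\cap Z=\emptyset$, the two tracers agree during this time. Thus
\[
\EE_\xi e^{\varphi(X_{g'+t})}\ge e^{-Cg}\,\EE\big[e^{\varphi(X_t)};\,|Z|\le CT\big]\ge\tfrac12e^{-Cg}\,\EE e^{\varphi(X_t)}.
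\]
Replacing $g'+t$ by $t$ on the left costs another factor $e^{Cg}$.
\end{proof}

\section{Proof of the law of large numbers}\label{sec:lln}

\subsection{Strategy of proof}

We have to show that $\cL$ has only one zero. The \emph{mean velocity} of an invariant measure $\mu$ of $(\xi_t)$ is $\int\sum_zz\,c_z\,\dd\mu$. If $\mu$ is ergodic, then $X_t/t$ converges to its mean velocity $\PP_\mu$-almost surely.

\begin{definition}
A probability measure $\mu$ on states is \emph{sparse} if there is a constant $C$ such that $\int D_{w,L}\,\dd\mu\le C\,U(w)\log(2+L)$ for all $w$ and $L$.
\end{definition}

\begin{definition}
Let $u\ne0$. A \emph{ballistic family with velocity $u$} is a non-zero measure $\Gamma$ on paths with the following properties.
\begin{enumerate}[(B1)]
\item $\Gamma\le C\,\PP(X\in\cdot)$.
\item There is a function $h(t)=o(t)$ such that $|X_t-ut|\le h(t)$ for all $t$, $\Gamma$-almost everywhere.
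\item $\sum_{k=0}^\infty\Gamma(u\cdot X_k\in[j,j+1))\le C$ for all $j\in\Z$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:zeros}
Every zero of $\cL$ is the mean velocity of a sparse invariant measure.
\end{proposition}

\begin{proposition}\label{prop:family}
If some sparse invariant measure has non-zero mean velocity, then a ballistic family exists.
\end{proposition}

\begin{proposition}\label{prop:escape}
Suppose that a ballistic family with velocity $u$ exists, and let $\mu$ be any sparse invariant measure. Then $\PP_\xi(X_t/t\to u)>0$ for $\mu$-almost every $\xi$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
The zero set of $\cL$ is the subdifferential $\partial\cH(0)$, which is not empty. Suppose that it differs from $\{0\}$. By Propositions~\ref{prop:zeros} and~\ref{prop:family}, there is a ballistic family with some velocity $u$. By Proposition~\ref{prop:escape}, almost every ergodic component of every sparse invariant measure has velocity $u$. By Proposition~\ref{prop:zeros} again, every zero of $\cL$ equals $u$.

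In either case $\partial\cH(0)$ is a single point $v$, so the convex function $\cH$ is differentiable at $0$. The exponential bound follows from the large-deviation upper bound. The Borel-Cantelli lemma and (F3) give almost-sure and $L^1$ convergence.
\end{proof}

\subsection{Sparse invariant measures}

\begin{proof}[Proof of Proposition~\ref{prop:zeros}]
Let $\cL(v)=0$. By Theorem~\ref{thm:ldp}, there are $\varepsilon_T\to0$ such that the events $\{|X_T/T-v|\le\varepsilon_T\}$ have probability $e^{-o(T)}$. Let $\mathbb Q_T$ be $\PP$ conditioned on this event. Let $\mu$ be a weak limit point of $T^{-1}\int_0^T\mathbb Q_T(\xi_t\in\cdot)\,\dd t$.

Let $M$ be the Dynkin martingale of $X$, or of a local function of $\xi_t$. Its jumps and jump rates are bounded, so $\PP(|M_T|>\varepsilon T)\le Ce^{-c(\varepsilon)T}$. Hence $M_T/T\to0$ in $\mathbb Q_T$-probability. It follows that $\mu$ has mean velocity $v$, and that it annihilates the generator applied to any local function. So $\mu$ is invariant.

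By Lemma~\ref{lem:occupation} and Jensen's inequality,
\[
E_{\mathbb Q_T}\sum_{k<T}D_{w,L}(\xi_{\sigma+k})\le8U(w)\big(CT\log(2+L)+o(T)\big).
\]
We integrate over $\sigma\in[0,1]$ and pass to the limit, using that $D_{w,L}$ is local. This shows that $\mu$ is sparse.
\end{proof}

From now on $b$ runs through the powers of two. We put $\alpha=1/(8d)$ and $m=8(d+1)$.

\begin{lemma}\label{lem:typical}
Let $\mu$ be sparse and invariant. For $\mu$-almost every $\xi$, the set $S=S(\xi)$ has the following properties.
\begin{enumerate}[(a)]
\item For all large $t$, we have $p_t*\one_S\le Ct^{-1/4}$ on $B_{t^4}$.
\item For all large $b$, and all $z$ with $b/2\le|z|\le4b$, we have $|S\cap B_{b^\alpha}(z)|<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), $U(\one_{B_r})\le Cr^2$. Sparseness and Markov's inequality give
\begin{equation}\label{eq:balls}
\mu\Big(\max_{|z|\le r^{10}}|S\cap B_r(z)|>r^{5/2}\Big)\le Cr^{-1/2}\log r,\qquad r\ge2.
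\end{equation}
Outside this event, (F1) and a covering by balls of radius $r$ give the bound in (a) for $r^2\le t\le4r^2$. The right-hand side of~\eqref{eq:balls} is summable over dyadic $r$, which proves (a).

For (b), run the stationary process for time $t=cb$, with $c$ small. By (F3), $O_t\subset B_{b/8}$ except with probability $Ce^{-cb}$. On this event, the known labels at distance more than $b/4$ from $X_t$ lie in $\Phi_{0,t}(S(\xi_0))$. Suppose that $\xi_0$ satisfies the bound in (a) for this $t$. By (F2), the probability that $\Phi_{0,t}(S(\xi_0))$ has $m$ points in some ball of radius $b^\alpha$ centred in $B_{5b}$ is at most
\[
Cb^d\big(Cb^{d\alpha}b^{-1/4}\big)^m\le C/b.
\]
Since $\xi_t$ has law $\mu$, this and~\eqref{eq:balls} show that the $\mu$-probabilities that (b) fails at scale $b$ are summable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Choose an ergodic component $\mu'$ with velocity $u\ne0$ under which Lemma~\ref{lem:typical}(a) holds almost surely. Extend the stationary process, together with its clocks and labels, to negative times, keeping $X_0=0$. Then $X_t/t\to u$ as $t\to\pm\infty$.

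Call a label \emph{ancient} if it is known but has never been in the window. The entrances of ancient labels into the window form a stationary point process. Those during $(0,T]$ concern distinct labels of $S(\xi_0)$, so by Lemma~\ref{lem:returns} their number is $o(T)$ in probability. By (F3) it is also $o(T)$ in mean. Hence the intensity is zero, and ancient labels are never seen.

Consider a label of $S(\xi_0)$ that is outside the window at time $0$ and enters it at a first time $t>0$. It is not ancient, so it last left the window at some time $-s\le0$. In between it followed the free flow. Almost surely, $|X_t-X_{-s}|\ge|u|(s+t)/2$ whenever $s+t$ is large. On the other hand, apply (F1) and (F3) from time $-n$, together with the Borel-Cantelli lemma. For all large $n$, no free trajectory that meets the window during $[-n,n]$ travels farther than $n^{2/3}$ in that interval. Hence $s+t$ is bounded by a finite random variable. So only finitely many labels of $S(\xi_0)$ are seen after time $0$.

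Call $k\in\Z$ a \emph{record} if $u\cdot(X_k-X_{k-i})\ge|u|^2i/2$ for all $i\ge1$. The sequence $u\cdot X_k-|u|^2k/2$ tends to $-\infty$ as $k\to-\infty$, and a point where it is maximal over $k\le0$ is a record. By stationarity, $0$ is a record with positive probability. At distinct records, the values of $u\cdot X_k$ differ by at least $|u|^2/2$. Stationarity therefore gives
\begin{multline*}
\sum_{k\ge0}\PP_{\mu'}\big(0\text{ is a record},\ u\cdot X_k\in[j,j+1)\big)\\
=\sum_{k\ge0}\PP_{\mu'}\big(-k\text{ is a record},\ -u\cdot X_{-k}\in[j,j+1)\big)\le1+2/|u|^2.
\end{multline*}

By Egorov's theorem we can choose $k_0$ and $h(t)=o(t)$ such that the following event has positive probability: $0$ is a record, at most $k_0$ labels of $S(\xi_0)$ are seen at times $t\ge0$, and $|X_t-ut|\le h(t)$ for all $t\ge0$. Let $\Gamma$ be the law of $(X_t)_{t\ge0}$ restricted to this event. Then (B2) and (B3) hold, and (B1) follows from (F4).
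\end{proof}

\subsection{Proof of Proposition~\ref{prop:escape}}

Let $\Gamma$ be the ballistic family. Put $K=8/|u|$ and $r=r_b=\sqrt b\,\log b$, and let $A_b=\{y:b<|y|\le2b\}$. We call an event at scale $b$ \emph{negligible} if its probability is $O(b^{-k})$ for every $k$.

\medskip
\noindent\emph{Step 1: ballistic paths pass few known labels.} For a path $X$ and a state $\xi$, define
\[
\Psi_b(X,\xi)=b^{-d/2}\sum_{0\le k\le Kb}|S(\xi)\cap B_{3r}(X_k)|.
\]
Let $G(y)=\sum_{k\le Kb}\Gamma(X_k=y)$. Its total mass is at most $Cb$, and by (B3) its mass in each slab $\{u\cdot y\in[i,i+1)\}$ is at most $C$. Summing (F1) over slabs gives
\[
\|p_j*G\|_\infty\le C\min\big\{(1+j)^{-(d-1)/2},\ b\,(1+j)^{-d/2}\big\}.
\]
Since $d\ge3$, it follows that $U(G*\one_{B_{3r}})\le Cr^d\log b$. By sparseness,
\[
\iint\Psi_b\,\dd\Gamma\,\dd\mu\le C(\log b)^{d+1}.
\]
By the Borel-Cantelli lemma, $\Gamma\otimes\mu$-almost everywhere we have $\Psi_b\le b^{1/100}$ for all large $b$. Now use Fubini's theorem, (B1) and (B2). For $\mu$-almost every $\xi$ there is $b_1$ such that the path event
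\[
E=\big\{|X_t-ut|\le h(t)\text{ for all }t,\quad\Psi_b(X,\xi)\le b^{1/100}\text{ for all }b\ge b_1\big\}
\]
has $\PP(E)>0$. Fix such a $\xi$ that also has the properties in Lemma~\ref{lem:typical}, and write $S=S(\xi)$.

\medskip
\noindent\emph{Step 2: hiding the distant labels.} Link $x,x'\in S$ if $|x-x'|\le10\max(|x|,|x'|)^{\alpha/2}$, and call the connected components \emph{clusters}. By Lemma~\ref{lem:typical}(b), every cluster that contains a sufficiently distant point has fewer than $m$ points. Let $b_0$ be large. Let $\xi'$ be obtained from $\xi$ by putting $*$ on all clusters that meet $B_{b_0}$. This changes finitely many sites.

For each remaining cluster $\cC$, let $\ell_\cC=\min_{x\in\cC}|x|^{\alpha/2}$, and let $Q_\cC$ be the $\ell_\cC$-neighbourhood of $\cC$. These sets are disjoint. The \emph{frozen dynamics} is obtained by switching off, for each $\cC$, all bonds that meet $Q_\cC$ during $[0,\ell_\cC]$.

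The unused clocks of the bonds inside $Q_\cC$ define a random permutation $\pi_\cC$ of $Q_\cC$. These permutations are independent of each other and of the clocks of the frozen dynamics. Let $\tilde\xi$ be the random state obtained from $\xi'$ by applying all the $\pi_\cC$. We write $\tilde\PP'$ for the frozen dynamics started from $\tilde\xi$, averaged over the $\pi_\cC$. We write $\tilde\PP$ for the frozen dynamics started from $*$ everywhere. We claim that
\begin{equation}\label{eq:frozen}
\tilde\PP'(E)-\PP_{\xi'}(E)\to0,\qquad\tilde\PP(E)-\PP(E)\to0\qquad\text{as }b_0\to\infty.
\end{equation}

To see this, run the original and the frozen process with the same clocks and the same sequential construction. Suppose that in the original process, for every $\cC$ and throughout $[0,\ell_\cC]$,
\begin{itemize}
\item the labels of $\cC$ stay within distance $\ell_\cC/2$ of their starting points, and
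\item the window and all other known labels stay at distance more than $R$ from $Q_\cC$.
\end{itemize}
Then the labels of $\cC$ have the same positions in both processes from time $\ell_\cC$ on, and the two tracers agree forever. By (F1) and (F3), the supposition fails with probability at most $\sum_\cC Ce^{-c\ell_\cC}$, which tends to zero as $b_0\to\infty$. This proves the first limit. The second follows in the same way, with no initially known labels.

Let $\beta(y)$ be the probability that $\tilde\xi(y)\ne*$. It vanishes outside the sets $Q_\cC$. By (F1),
\begin{equation}\label{eq:beta}
\sum_{y\in Q_\cC}\beta(y)=|\cC|,\qquad\beta(y)\le C\ell_\cC^{-d/2}\le C|y|^{-1/32}\quad\text{for }y\in Q_\cC.
\end{equation}
Let $y_1,y_2,\dots$ be the initial sites of the labels that are seen, in the order of first sighting, and put $W=\sum_i\beta(y_i)^2$.

\medskip
\noindent\emph{Step 3: the squared bias is small.} We show that for every $\delta>0$,
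\begin{equation}\label{eq:W}
\tilde\PP(E\cap\{W>\delta\})\to0\qquad\text{as }b_0\to\infty.
\end{equation}
Let $f=\beta^2\one_{A_b}$ and $W_b=\sum_if(y_i)$, so that $W=\sum_{b\ge b_0/4}W_b$. Let $t=cb$ with $c$ small, and let $\pi(y)$ be the position at time $t$ of the label starting at $y\in A_b$.

Up to negligible events, these labels move at most $Cb^\alpha$ by time $b^\alpha$. After that time they meet no frozen bond, because a bond that is frozen at time $s$ is at distance at least $cs^{2/\alpha}$ from the origin. So by (F1) and (F3), the following statements hold on $E$ outside a negligible event.
\begin{enumerate}[(i)]
\item $|\pi(y)-y|\le r$ for all $y\in A_b$, and no label from $A_b$ is seen by time $t$.
\item No label from $A_b$ is first seen after time $Kb$. Indeed, for $s\ge Kb$ we have $|X_s|\ge|u|s/2$, while an unseen label from $A_b$ is within $2b+|u|s/8\le3|u|s/8$ of the origin.
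\item For each integer $k\le Kb$, at most $(\log b)^2$ labels are first seen during $(k,k+1]\cap(t,\infty)$, and at time $t$ they lie in $B_r(X_k)$.
\end{enumerate}
Let $Z$ be the set of positions at time $t$ of the labels first seen during $(t,Kb]$. If $E$ or (iii) fails, put $Z=\emptyset$ instead. Outside a negligible event, $W_b\one_E=\sum_yf(y)\one\{\pi(y)\in Z\cap B_r(y)\}$.

Use the sequential construction. Outside a negligible event, $Z$ does not change if, during $[0,t]$, we switch off all bonds that are not contained in $B_{b/2}$. The reason is that these bonds exchange only unknown labels, by (F3). Outside a negligible event, $(\pi(y))_{y\in A_b}$ depends only on the clocks of those same bonds during $[0,t]$. So up to negligible events, $Z$ and $\pi$ agree with independent random variables.

By (F1), $\pi(y)$ takes any given value with probability at most $Cb^{-d/2}$. Using (iii), \eqref{eq:beta} and the definition of $E$, we obtain
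\begin{align*}
\tilde\EE[W_b;E]&\le Cb^{-d/2}\,\tilde\EE\sum_{z\in Z}\ \sum_{y\in B_r(z)}f(y)+Cb^{-1}\\
&\le C(\log b)^2\,b^{-1/32}\,\tilde\EE[\Psi_b(X,\xi);E]+Cb^{-1}\le Cb^{-1/50}.
\end{align*}
The constants do not depend on $b_0$. Summing over $b\ge b_0/4$ proves~\eqref{eq:W}.

\medskip
\noindent\emph{Step 4: the likelihood ratio.} Condition on the clocks and uniform variables of the frozen dynamics. Then $y_{i+1}$ is a function of the marks at $y_1,\dots,y_i$. Under both $\tilde\PP$ and $\tilde\PP'$, the initial configurations in the different sets $Q_\cC$ and at the remaining sites are independent. Hence the likelihood ratio of the first $i$ marks is $M_i=\prod_\cC M_i^\cC$, where
\[
M_i^\cC=E_{\pi_\cC}\prod_{x\in\cC:\ \pi_\cC(x)\in\{y_1,\dots,y_i\}}\frac{\one\{\text{the mark at }\pi_\cC(x)\text{ equals }\xi(x)\}}{\rho^{\xi(x)}(1-\rho)^{1-\xi(x)}}.
\]
Here $E_{\pi_\cC}$ averages over $\pi_\cC$ only. Each $M^\cC$ is a $\tilde\PP$-martingale starting at $1$. Step $i+1$ changes only the factor with $y_{i+1}\in Q_\cC$. It changes it by at most $\vartheta^{-m}\beta(y_{i+1})$, because the product under the expectation lies in $[0,\vartheta^{-m}]$ and is altered only if $y_{i+1}\in\pi_\cC(\cC)$.

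Let $\tau$ be the first $i$ such that $\sum_{j\le i+1}\beta(y_j)^2>\delta$ or $\min_\cC M_i^\cC<1/2$. Then $\sum_\cC\tilde\EE(M_\tau^\cC-1)^2\le\vartheta^{-2m}\delta$. By Chebyshev's inequality, the second cause of stopping has probability at most $4\vartheta^{-2m}\delta$.

For $i<\tau$ we have $|M_{i+1}-M_i|\le2\vartheta^{-m}\beta(y_{i+1})M_i$. Hence $\tilde\EE M_{\tau\wedge i}^2\le\exp(4\vartheta^{-2m}\delta)$ for all $i$. So the stopped martingale converges in $L^2$, and $\tilde\EE|M_\tau-1|\le C\sqrt\delta$ for $\delta\le1$. Therefore
\[
\tilde\PP'(E)\ge\tilde\EE\big[M_\tau;\,E\cap\{\tau=\infty\}\big]\ge\tilde\PP(E)-\tilde\PP(E\cap\{W>\delta\})-C\sqrt\delta.
\]
Choose first $\delta$ small and then $b_0$ large. By \eqref{eq:frozen} and \eqref{eq:W}, we obtain $\PP_{\xi'}(E)>0$.

\medskip
\noindent\emph{Step 5: restoring the nearby labels.} Let $k$ be the number of known sites erased in passing from $\xi$ to $\xi'$. The argument for (ii) also applies under $\PP_{\xi'}$. Together with (F3), it shows that on $E$ at most $b^2$ labels from $A_b$ are ever seen, outside a negligible event. By Lemma~\ref{lem:typical}(b), $A_b$ contains at least $cb^d$ sites where $\xi=*$.

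Choose $k$ of these sites uniformly at random. For large $b$, the probability that $E$ occurs and one of their labels is seen is less than $\PP_{\xi'}(E)$. So for some choice, with positive probability $E$ occurs and none of them is seen. Let $\xi''$ be $\xi'$ with the $k$ erased marks placed at these sites. Marks that are never seen do not affect the path, so $\PP_{\xi''}(E)>0$.

The state $\xi''$ arises from $\xi$ by finitely many exchanges along bonds of $\LL$, all inside some ball $B$. For small $s>0$, the following has positive $\PP_{\xi''}$-probability: $E$ occurs, and neither a tracer clock nor a bond meeting $B$ rings before time $s$. Under $\PP_\xi$, these clocks have a positive probability of performing exactly the required exchanges before time $s$, and nothing else. They are independent of all other randomness, and on these two events the processes agree from time $s$ on. Hence $\PP_\xi(E)>0$. Since $X_t/t\to u$ on $E$, the proposition follows.\qed

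\section{Proof of symmetry and transport}\label{sec:sym}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
Let $\eta_t$ be the configuration seen from the tracer. Let $\Theta$ be the time reversal on $[0,T]$ of $\eta$ and of the increments of $X$, so that $X_T\circ\Theta=-X_T$. For $F=0$ the Bernoulli measure is reversible, and the law $\PP^0$ is invariant under $\Theta$. By Girsanov's formula,
\[
\frac{\dd\PP}{\dd\PP^0}=\exp\Big(\frac{F\cdot X_T}2-\int_0^T\sum_z(q(z)-q_0(z))(1-\eta_t(z))\,\dd t\Big).
\]
Hence $\mathbb Q=\PP\circ\Theta^{-1}$ has density $e^{-F\cdot X_T}$ with respect to $\PP$. This gives $\EE e^{p\cdot X_T}=\EE e^{-(F+p)\cdot X_T}$, and so $\cH(p)=\cH(-F-p)$. If $F=0$, then $\cH$ is even and $v=0$.

The relative entropy of $\mathbb Q$ with respect to $\PP$ equals $F\cdot\EE X_T$, so $F\cdot v\ge0$. Suppose that $F\ne0$ and $F\cdot v=0$. Then this entropy is $o(T)$. The time averages of the law of $\eta_t$ are the same under $\PP$ and $\mathbb Q$. Let $\lambda$ be one of their limit points.

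Fix a bond $\{x,y\}\subset\LL$ and a local function $\phi$, and let $\eta^{xy}$ be $\eta$ with the values at $x$ and $y$ exchanged. Let $J^\phi_T$ be the sum of $\phi(\eta_{t-})$ over the transitions $\eta\to\eta^{xy}\ne\eta$ in $[0,T]$ at which the tracer does not move. Under $\PP$, the difference
\[
J^\phi_T-a(y-x)\int_0^T\phi(\eta_t)\,\one\{\eta_t(x)\ne\eta_t(y)\}\,\dd t
\]
is a martingale with bounded jumps and jump rates. By the entropy inequality, its mean under $\mathbb Q$ is $o(T)$. Time reversal turns $J_T^\phi$ into the same sum for the function $\eta\mapsto\phi(\eta^{xy})$. Comparing means, we find $\int\phi(\eta)\,\dd\lambda=\int\phi(\eta^{xy})\,\dd\lambda$. As $\LL$ is connected, $\lambda(\eta(z)=1)$ does not depend on $z$.

Unknown labels carry Bernoulli($\rho$) marks. So Lemma~\ref{lem:occupation}, with $w=\one_{B_r}$, gives
\[
\sum_{z\in B_r\cap\LL}|\lambda(\eta(z)=1)-\rho|\le Cr^2.
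\]
Since $d\ge3$, it follows that $\lambda(\eta(z)=1)=\rho$ for all $z$. Then $v=(1-\rho)\sum_zz\,q(z)$, and
\[
F\cdot v=(1-\rho)\sum_zq_0(z)\,(F\cdot z)\sinh(F\cdot z/2)>0.
\]
This contradicts $F\cdot v=0$.
\end{proof}

\end{document}
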